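\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\TT{\mathbb{T}}
\newcommand\PP{\mathbb{P}}
\newcommand\x{\mathbf{x}}
\newcommand\ma{\mathbf}
\newcommand\bal{\boldsymbol{\alpha}}
\newcommand\bbe{\boldsymbol{\beta}}
\newcommand\ve{\varepsilon}
\renewcommand\d{\,\mathrm{d}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\SL}{SL}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Diagonal quadrics and the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quadratic Weyl sums are shown to be Gowers uniform as functions of the
frequency. This is used to prove the Manin conjecture for every smooth
intersection of $R\ge 2$ diagonal quadrics over $\QQ$ in at least
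$(4-\theta)R$ variables, where $\theta>0$ is an absolute constant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

Let $R\ge 2$ and let $X\subset\PP^{s-1}$ be a smooth complete intersection of
$R$ diagonal quadrics
\begin{equation}\label{eq:X}
\ma{a}_1x_1^2+\dots+\ma{a}_sx_s^2=\ma{0},
\end{equation}
with $\ma{a}_1,\dots,\ma{a}_s\in\ZZ^R$. Smoothness means that any $R$ of the
$\ma{a}_i$ are linearly independent. Fix a norm on $\RR^s$, represent rational
points by primitive integer vectors $\x$, and put
$$
N(B)=\#\{x\in X(\QQ): \|\x\|^{s-2R}\le B\}.
$$
In the range that concerns us $X$ is a Fano variety of Picard rank one. The
conjecture of Manin \cite{fmt} then asks for $N(B)$ to grow linearly, with a
leading constant $c_X$ described by Peyre \cite{peyre}.

The circle method confirms this for $s\ge 4R+1$, as in the work of Cook
\cite{cook} and Br\"udern and Cook \cite{bc}. At that point it meets the
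square-root barrier. One expects about $P^{s-2R}$ solutions of size $P$, while
a product of $s$ Weyl sums of length $P$ typically has size $P^{s/2}$. When
$s\le 4R$, therefore, the minor arcs cannot be estimated in absolute value. For
forms that are not diagonal, Birch \cite{birch} needs a number of variables
that is quadratic in $R$, Rydin Myerson \cite{rm} needs $9R$, and Li, Rydin
Myerson and Vishe \cite{lrv} need $10$ when $R=2$. Kim and Yeon \cite{ky} have
recently studied such systems through moment estimates from homogeneous
dynamics. Our main result passes the barrier by a positive proportion of the
variables.

\begin{thm}\label{main}
There is an absolute constant $\theta>0$ such that, whenever
$s\ge(4-\theta)R$, we have $N(B)=(c_X+o(1))B$ as $B\to\infty$, with Peyre's
constant $c_X$. Moreover $X$ satisfies the Hasse principle and weak
approximation.
\end{thm}

The same barrier is central to the arithmetic of Ch\^atelet surfaces, which was
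our starting point. De la Bret\`eche and Browning \cite{bb}, following their
work with Peyre \cite{bbp}, count points on these surfaces by passing to
torsors on which binary forms are written as sums of two squares. When the
underlying quartic form splits, the torsors are given by
$$
L_i(u,v)=y_i^2+z_i^2\qquad(1\le i\le 4).
$$
Eliminating $u$ and $v$ leaves two diagonal quadrics in eight variables, so
that $s=4R$. These were handled by Heath-Brown \cite{hb} using lattice point
counting, and certain other pairs in eight variables by Browning and Munshi
\cite{bm}. Matthiesen \cite{matt} allows any number of linear forms, and so
goes far below the barrier. Her argument requires all the squares to occur in
pairs with proportional coefficient vectors, since it is an argument about the
fairly dense set of values of a binary quadratic form. For cubic forms,
Br\"udern and Wooley \cite{bw1} pass the corresponding barrier for pairs of
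equations with a special block structure. Theorem~\ref{main} asks nothing of
the coefficients beyond smoothness.

We deduce it from an estimate that treats single squares and sums of two
squares together. Let $d\in\{1,2\}$ and $s=dk$. Let
$\ma{a}_1,\dots,\ma{a}_k\in\ZZ^R$ be such that any $R$ of them are linearly
independent. For $1\le i\le k$ let $w_i:\RR^d\to\RR$ be smooth and compactly
supported, and let $\lambda_i:\ZZ^d\to\RR$ be periodic modulo an integer
$M\ge1$. For $\ma{b}\in\ZZ^R$ and $P\ge2$ we consider
$$
S(P)=\sum_{\substack{\x_1,\dots,\x_k\in\ZZ^d\\
\ma{a}_1|\x_1|^2+\dots+\ma{a}_k|\x_k|^2=\ma{b}}}\
\prod_{i=1}^k\lambda_i(\x_i)w_i\Big(\frac{\x_i}{P}\Big),
$$
where $|\cdot|$ is the Euclidean norm.

\begin{thm}\label{mainS}
There is an absolute constant $\theta>0$ with the following property. If
$R\ge2$ and $s\ge(4-\theta)R$, then there exists $\delta=\delta(R,s)>0$ such
that
$$
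S(P)=\mathfrak{S}(\ma{b})\,\mathfrak{J}(\ma{b}/P^2)\,P^{s-2R}
+O(P^{s-2R-\delta}).
$$
Here $\mathfrak{S}$ and $\mathfrak{J}$ are the singular series and the singular
integral in \eqref{eq:SJ}, both of which converge absolutely. The implied
constant is independent of $\ma{b}$.
\end{thm}

The case $d=2$ has a consequence for the function $r$ that counts
representations as a sum of two squares. Let $L_1,\dots,L_k$ be integral linear
forms in $n$ variables, any $n$ of which are independent, and let
$W_1,\dots,W_k$ be smooth functions with compact support in $(0,\infty)$. If
$n+2\le k\le(2+\frac{\theta}{2})n$, then
\begin{equation}\label{eq:r}
\sum_{\ma{u}\in\ZZ^n}\prod_{i=1}^k r\big(L_i(\ma{u})\big)
W_i\Big(\frac{L_i(\ma{u})}{P^2}\Big)=CP^{2n}+O(P^{2n-\delta})
\end{equation}
for a suitable constant $C$. In this range \eqref{eq:r} supplies a power saving
for the smoothed sums of \cite{hb} and \cite{matt}. A power saving for the
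related sum of the divisor function over $x^4+y^4$ is due to Leung and Pandey
\cite{lp}.

The proof of Theorem~\ref{mainS} finds cancellation in the minor arc integral
itself. After normalisation, and away from a small set, a quadratic Weyl sum is
an essentially bounded function on $\RR/\ZZ$. The integral is then an average
of such functions along a system of linear forms. The Cauchy--Schwarz argument
of Gowers \cite{gowers} and Green and Tao \cite{gt} applies to it, with the
frequency playing the part usually taken by the integer variable. The order of
the resulting Gowers norm does not grow with $R$. Furthermore, about $R/2$ of
the Weyl sums can be retained simultaneously, so that their savings multiply.
Each saving comes from the mixing of the horocycle flow, whose connection with
theta sums is well known (see Marklof \cite{marklof}, for example). Repeated
use of Cauchy's inequality on diagonal systems is also a feature of the work of
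Br\"udern and Wooley \cite{bw2}, where it serves to bound moments.

The limits of the method should be made clear. The constant $\theta$ is
effective but extremely small, so that the theorems include $s=4R$ for every
$R\ge2$, but $s<4R$ only for very large $R$. The forms must be diagonal. In
particular we prove nothing about quartic del Pezzo surfaces, where $(R,s)=(2,5)$,
or about irreducible binary forms of degree five or more.

\section{Quadratic exponential sums}\label{s:sums}

We write $\TT=\RR/\ZZ$ and $e(t)=e^{2\pi it}$. Implied constants may depend on
$\ve>0$ and on the data $R,k,M,\ma{a}_i,w_i,\lambda_i$, but never on $P$ or
$\ma{b}$. We take $P$ to be large in terms of these data.

In this section $(w,\lambda)$ is any one of the pairs $(w_i,\lambda_i)$. Put
\begin{align*}
F(\alpha)&=\sum_{\x\in\ZZ^d}\lambda(\x)w(\x/P)e(\alpha|\x|^2),\\
G(a,q;\ma{n})&=\frac{1}{(Mq)^d}\sum_{\x\bmod Mq}\lambda(\x)
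e\Big(\frac{a|\x|^2}{q}+\frac{\ma{n}\cdot\x}{Mq}\Big),\\
I(t;\ma{u})&=\int_{\RR^d}w(\ma{z})e(t|\ma{z}|^2-\ma{u}\cdot\ma{z})\d\ma{z}.
\end{align*}
We omit the last argument of $G$ or $I$ when it is $\ma{0}$. The classical
estimates for Gauss sums and Fresnel integrals give
\begin{equation}\label{eq:GI}
G(a,q;\ma{n})\ll q^{-d/2}\gcd(a,q)^{d/2},\qquad
I(t;\ma{u})\ll(1+|t|)^{-d/2}.
\end{equation}
Integration by parts gives $I(t;\ma{u})\ll_A|\ma{u}|^{-A}$ for every $A$, once
$|\ma{u}|$ exceeds a suitable multiple of $1+|t|$.

For $\alpha\in\TT$ let $q=q(\alpha)\le P$ be the least positive integer for
which we can write $\alpha=a/q+\beta$ with $|\beta|\le 1/(qP)$. Then
$\gcd(a,q)=1$. We define
$$
Z(\alpha)=1+P^2|\beta|,\qquad H(\alpha)=q(\alpha)Z(\alpha),\qquad
K(\alpha)=\frac{2P}{H(\alpha)}.
$$
Both $H(\alpha)$ and $K(\alpha)$ lie in $[1,2P]$. For any integers $a'$ and
$q'\ge1$ we have
\begin{equation}\label{eq:best}
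q'+P^2|q'\alpha-a'|\ge\tfrac12H(\alpha).
\end{equation}
This is clear if $a'/q'=a/q$. Otherwise it follows from
$1\le|aq'-a'q|\le q'/P+P|q'\alpha-a'|$. If $K(\alpha)\ge K$, then $q\le 2P/K$
and $|\beta|\le 2/(qKP)$, whence
\begin{equation}\label{eq:tail}
\meas\{\alpha\in\TT:K(\alpha)\ge K\}\ll K^{-2}.
\end{equation}

\begin{lemma}\label{weyl}
For every $\alpha\in\TT$ we have
$$
F(\alpha)\ll P^dH(\alpha)^{-d/2}\ll P^{d/2}K(\alpha)^{d/2}.
$$
If $q\le P^{1/4}$ and $\beta\ll P^{-7/4}$, then for any $a\in\ZZ$ and $A>0$ we
have
$$
F(a/q+\beta)=P^dG(a,q)I(P^2\beta)+O_A(P^{-A}).
$$
\end{lemma}

\begin{proof}
Poisson summation modulo $Mq$ yields
$$
F(a/q+\beta)=P^d\sum_{\ma{n}\in\ZZ^d}G(a,q;\ma{n})
I\Big(P^2\beta;\frac{P\ma{n}}{Mq}\Big).
$$
Take $q=q(\alpha)$, so that $P/q\ge\frac12Z(\alpha)$. The rapid decay of $I$
is then available for all but $O(1)$ values of $\ma{n}$, and the first claim
follows from \eqref{eq:GI}. Under the hypotheses of the second claim it is
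available for every $\ma{n}\ne\ma{0}$, with $P/q\ge P^{3/4}$.
\end{proof}

\section{Preliminary steps}\label{s:prelim}

From now on $s\ge(4-\theta)R$, where $0<\theta\le\frac1{200}$ will be chosen
in \S\ref{s:end}. In particular $s\ge 2R+4$. Let $F_i,G_i,I_i$ be the functions
of \S\ref{s:sums} attached to $(w_i,\lambda_i)$, and put
$\ell_i(\bal)=\ma{a}_i\cdot\bal$. Then
\begin{equation}\label{eq:circle}
S(P)=\int_{\TT^R}\mathcal{F}(\bal)\d\bal,\qquad
\mathcal{F}(\bal)=e(-\ma{b}\cdot\bal)\prod_{i=1}^kF_i\big(\ell_i(\bal)\big).
\end{equation}
Any $R$ of the forms $\ell_i$ define a surjective endomorphism of $\TT^R$,
which preserves Haar measure.

Let $\mathfrak{M}$ be the union of the disjoint boxes
$\ma{v}/q+[-P^{-7/4},P^{-7/4}]^R$, for $q\le P^{1/4}$ and $\ma{v}$ modulo $q$
with $\gcd(\ma{v},q)=1$. Let $\mathfrak{m}=\TT^R\setminus\mathfrak{M}$. We
claim that
\begin{equation}\label{eq:minor}
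\prod_{i=1}^kH\big(\ell_i(\bal)\big)\gg P^{1/4}\qquad(\bal\in\mathfrak{m}).
\end{equation}
To see this, solve for $\bal$ in terms of $\ell_1(\bal),\dots,\ell_R(\bal)$.
We find that $\bal$ lies within $O(P^{-2}\max_iZ(\ell_i(\bal)))$ of a rational
point whose denominator is $O(\prod_iq(\ell_i(\bal)))$. If the product in
\eqref{eq:minor} were a small enough multiple of $P^{1/4}$, this would place
$\bal$ in $\mathfrak{M}$. In the other direction, \eqref{eq:best} shows that
\begin{equation}\label{eq:major}
K\big(\ell_i(\bal)\big)\gg P^{1/2}\qquad(\bal\in\mathfrak{M},\ 1\le i\le k).
\end{equation}

The singular series and singular integral are
\begin{equation}\label{eq:SJ}
\begin{split}
\mathfrak{S}(\ma{b})&=\sum_{q=1}^\infty
\sum_{\substack{\ma{v}\bmod q\\ \gcd(\ma{v},q)=1}}
e\Big(-\frac{\ma{b}\cdot\ma{v}}{q}\Big)\prod_{i=1}^kG_i(\ell_i(\ma{v}),q),\\
\mathfrak{J}(\ma{y})&=\int_{\RR^R}e(-\ma{y}\cdot\bbe)
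\prod_{i=1}^kI_i(\ell_i(\bbe))\d\bbe.
\end{split}
\end{equation}

\begin{lemma}\label{majorarcs}
Both expressions in \eqref{eq:SJ} converge absolutely, and
$$
\int_{\mathfrak{M}}\mathcal{F}(\bal)\d\bal=
\mathfrak{S}(\ma{b})\mathfrak{J}(\ma{b}/P^2)P^{s-2R}+O(P^{s-2R-1/5}).
$$
\end{lemma}

\begin{proof}
Let $D\ne0$ be the product of the $R\times R$ minors of
$(\ma{a}_1,\dots,\ma{a}_k)$. Suppose that $q=p^j$ and $p\nmid\ma{v}$. Choose
$R$ indices $i$ for which $\gcd(\ell_i(\ma{v}),q)$ is largest. For each other
index this greatest common divisor divides $D$. Hence
$$
\sum_{\substack{\ma{v}\bmod q\\ p\nmid\ma{v}}}\prod_{i=1}^k\gcd(\ell_i(\ma{v}),q)
\ll\Big(\sum_{a\bmod q}\gcd(a,q)\Big)^R\le(j+1)^Rq^R.
$$
By multiplicativity the corresponding sum is $O(q^{R+\ve})$ for every $q$.
Since $d\le2$, it follows from \eqref{eq:GI} that the terms of
$\mathfrak{S}(\ma{b})$ with modulus $q$ have total absolute value
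$O(q^{R-s/2+\ve})=O(q^{-2+\ve})$.

Next let $Z\le|\bbe|\le2Z$ with $Z\ge1$, and choose $R$ indices for which
$|\ell_i(\bbe)|$ is smallest. For each other index $|\ell_i(\bbe)|\gg Z$. Thus
this region contributes
$$
\ll Z^{-d(k-R)/2}\Big(\int_0^{Z}(1+t)^{-d/2}\d t\Big)^R
\ll Z^{R-s/2+\ve}\le Z^{-2+\ve}
$$
to $\mathfrak{J}(\ma{y})$, in absolute value.

By Lemma~\ref{weyl} the integral over $\mathfrak{M}$ is, up to $O(1)$, the
stated main term with the series truncated to $q\le P^{1/4}$ and the integral
truncated to $[-P^{1/4},P^{1/4}]^R$. The two bounds above allow us to remove
the truncations.
\end{proof}

\section{Large values}\label{s:large}

Our aim here is to discard the part of the minor arcs on which the Weyl sums
are, on average, appreciably larger than their typical size. What will remain
is
$$
\mathfrak{n}=\Big\{\bal\in\TT^R:\prod_{i=1}^kK\big(\ell_i(\bal)\big)
\le P^{50\theta R}\Big\}.
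$$
For the rest of the paper we put $m=\lfloor R/2\rfloor$, so that
$R/3\le m\le R/2$.

We divide $\TT^R$ into $O((\log P)^{2k})$ cells, each defined by conditions
$$
Q_i\le q(\ell_i(\bal))<2Q_i,\qquad Z_i\le Z(\ell_i(\bal))<2Z_i\qquad(1\le i\le k),
$$
where $Q_i,Z_i\ge1$ are powers of $2$ with $Q_iZ_i\le2P$. For such a cell
$\mathcal{C}$ we write
$$
H_i=Q_iZ_i,\qquad K_i=\frac{2P}{H_i},\qquad
\mu_i=\frac{Q_i^2Z_i}{P^2}\le\frac{H_i^2}{P^2}=\frac4{K_i^{2}}.
$$
The $i$th pair of conditions confines $\ell_i(\bal)$ to a set of measure
$O(\mu_i)$. Therefore
\begin{equation}\label{eq:easy}
\meas(\mathcal{C})\ll\prod_{i\in J}\mu_i
\end{equation}
for any set $J$ of $R$ indices. The next result makes use of $m$ further
conditions. Its proof expands the Farey arcs in a Fourier series, a device
found in the work of Br\"udern \cite{brudern} and Bourgain \cite{bourgain}.

\begin{lemma}\label{measure}
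We have
$$
\meas(\mathcal{C})\ll\prod_{i=1}^k\mu_i^{R/k}\big(\mu_i+Q_i^{-1/2}\big)^{m/k}.
$$
\end{lemma}

\begin{proof}
Fix a Schwartz function $\psi\ge0$ with $\psi\ge1$ on $[-2,2]$ and with
$\widehat\psi$ supported in $[-1,1]$. The function
$$
\nu_i(\alpha)=\sum_{Q_i\le q<2Q_i}\ \sum_{a\in\ZZ}
\psi\Big(\frac{P^2}{Z_i}\Big(\alpha-\frac aq\Big)\Big)
$$
satisfies $\nu_i(\ell_i(\bal))\ge1$ on $\mathcal{C}$. It is a trigonometric
polynomial with coefficients
$$
\widehat\nu_i(n)=\frac{Z_i}{P^2}\,\widehat\psi\Big(\frac{nZ_i}{P^2}\Big)
\sum_{\substack{Q_i\le q<2Q_i\\ q\mid n}}q.
$$
Thus $\widehat\nu_i(0)\ll\mu_i$ and $\widehat\nu_i(n)\ll\mu_iQ_i^{-1}\tau_i(n)$,
where $\tau_i(n)$ counts the positive divisors of $n$ below $2Q_i$. Moreover
$\widehat\nu_i(n)=0$ for $|n|>Q_i^2/\mu_i$. Opening the fourth power gives
$$
\sum_{1\le n\le x}\tau_i(n)^4\le\sum_{q_1,\dots,q_4<2Q_i}
\frac{x}{\operatorname{lcm}(q_1,\dots,q_4)}\ll x(\log2Q_i)^{16}\ll xQ_i^{1/2}.
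$$
Let $p=(R+m)/m$, so that $3\le p\le4$. We deduce that
\begin{equation}\label{eq:lp}
\sum_{n\in\ZZ}|\widehat\nu_i(n)|^p\ll\mu_i^{p-1}\big(\mu_i+Q_i^{-1/2}\big).
\end{equation}

Now let $J$ be a set of $R+m$ indices. Such sets exist because
$k\ge s/2\ge3R/2$. By orthogonality,
$$
\meas(\mathcal{C})\le\int_{\TT^R}\prod_{i\in J}\nu_i(\ell_i(\bal))\d\bal
\le\sum_{\ma{n}\in\Lambda}\prod_{i\in J}|\widehat\nu_i(n_i)|,
$$
where $\Lambda=\{\ma{n}\in\ZZ^J:\sum_in_i\ma{a}_i=\ma{0}\}$. An element of
$\Lambda$ is determined by any $m$ of its coordinates, since the remaining $R$
vectors $\ma{a}_i$ are independent. Arrange $J$ in a circle and let $J'$ run
over the $R+m$ arcs of $m$ consecutive indices. Each index lies in $m$ arcs, so
H\"older's inequality bounds the last sum by
$$
\prod_{J'}\Big(\sum_{\ma{n}\in\Lambda}\prod_{i\in J'}|\widehat\nu_i(n_i)|^p
\Big)^{1/(R+m)}
\le\prod_{i\in J}\Big(\sum_{n\in\ZZ}|\widehat\nu_i(n)|^p\Big)^{1/p}.
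$$
Inserting \eqref{eq:lp}, we obtain
$$
\meas(\mathcal{C})\ll\prod_{i\in J}\mu_i^{R/(R+m)}
\big(\mu_i+Q_i^{-1/2}\big)^{m/(R+m)}.
$$
The lemma follows on taking the geometric mean over all $J$.
\end{proof}

\begin{lemma}\label{large}
There exists $\delta=\delta(R,s,\theta)>0$ such that
$$
\int_{\mathfrak{m}\setminus\mathfrak{n}}|\mathcal{F}(\bal)|\d\bal
\ll P^{s-2R-\delta}.
$$
If $s>4R$, the same bound holds for the integral over the whole of
$\mathfrak{m}$.
\end{lemma}

\begin{proof}
For a cell $\mathcal{C}$ let
$E=P^{2R-s}\int_{\mathcal{C}}|\mathcal{F}|$. Lemma~\ref{weyl} gives
\begin{equation}\label{eq:E}
E\ll P^{2R}\meas(\mathcal{C})\prod_{i=1}^kH_i^{-d/2}.
\end{equation}
Relabel the indices so that $H_1\le\dots\le H_k$, and put
$$
\gamma=\frac{2R}{k}-\frac d2,\qquad
\Delta=\prod_{i=1}^k\max\Big\{\frac{H_i}{H_R},\frac{H_R}{H_i}\Big\}.
$$
Then $\gamma k=2R-s/2\le\theta R/2$, and
\begin{equation}\label{eq:spread}
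\prod_iH_i\le H_R^k\Delta,\qquad \prod_iK_i\le K_R^k\Delta.
\end{equation}
Using \eqref{eq:easy} with $J=\{1,\dots,R\}$, we find that
\begin{equation}\label{eq:first}
E\ll\prod_{i\le R}H_i^{2-d/2}\prod_{i>R}H_i^{-d/2}
\le H_R^{\gamma k}\Delta^{-1/2}.
\end{equation}
If $s>4R$, then $\gamma k\le-\frac12$, and so $E\ll(\prod_iH_i)^{-1/(2k)}$. In
view of \eqref{eq:minor} this settles that case.

Suppose that $s\le4R$. Then $0\le\gamma\le\theta$, and also $R/k\ge\frac14$ and
$m/k\ge\frac1{12}$. Lemma~\ref{measure} and \eqref{eq:E} give
$$
E\ll\prod_{i=1}^kH_i^{\gamma}Z_i^{-R/k}\big(\mu_i+Q_i^{-1/2}\big)^{m/k}
\ll\prod_{i=1}^kH_i^\gamma\min\{H_i,K_i\}^{-1/24}.
$$
Since $\gamma+\frac1{24}\le\frac18$, it follows that
$$
E\ll H_R^{\gamma k}\min\{H_R,K_R\}^{-k/24}\Delta^{1/8}.
$$
The geometric mean of this bound and \eqref{eq:first} is
$$
E\ll H_R^{\gamma k}\min\{H_R,K_R\}^{-k/48}\Delta^{-3/16}.
$$
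We separate the cases $H_R\le K_R$ and $H_R>K_R$ and apply \eqref{eq:spread}.
Since $\gamma\le\frac1{96}$, the outcome is
$$
E\ll\Big(\prod_iH_i\Big)^{-1/96}+P^{\theta R/2}\Big(\prod_iK_i\Big)^{-1/48}.
$$
If $\mathcal{C}$ meets $\mathfrak{m}\setminus\mathfrak{n}$, then
$\prod_iH_i\gg P^{1/4}$ by \eqref{eq:minor}, and $\prod_iK_i>P^{50\theta R}$.
Hence $E\ll P^{-1/384}+P^{-\theta R/2}$, and it remains to sum over the cells.
\end{proof}

\section{Passage to Gowers norms}\label{s:gowers}

On $\mathfrak{n}$ we can no longer afford absolute values. For a bounded
measurable function $f$ on a torus $\TT^n$, write
$\partial_hf(\alpha)=f(\alpha+h)\overline{f(\alpha)}$. These operators commute,
and the Gowers norm of order $7$ is given by
$$
\|f\|_{U^7}^{128}=\int_{(\TT^n)^8}\partial_{h_1}\cdots\partial_{h_7}f(\alpha)
\d\alpha\d h_1\cdots\d h_7.
$$
Clearly $\|f\|_{U^7}\le\|f\|_\infty$. The following is a version of the
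generalised von Neumann inequality \cite{gt} in which $m$ functions, rather
than one, are measured in the Gowers norm.

\begin{lemma}\label{vonneumann}
Assume that $k\le4R$, and let $f_1,\dots,f_k$ be bounded measurable functions
on $\TT$. Then
$$
\Big|\int_{\TT^R}e(-\ma{b}\cdot\bal)\prod_{i=1}^kf_i\big(\ell_i(\bal)\big)
\d\bal\Big|\le\prod_{i\le m}\|f_i\|_{U^7}\prod_{i>m}\|f_i\|_\infty.
$$
\end{lemma}

\begin{proof}
We may suppose that $\|f_i\|_\infty=1$ for $i>m$. Since $k-m\le7(R-m)$, we can
partition $\{m+1,\dots,k\}$ into sets $J_1,\dots,J_7$, some possibly empty,
each having at most $R-m$ elements. For each $j$ the forms $\ell_i$ with
$i\le m$ or $i\in J_j$ are independent. Hence there are an integer $D\ge1$ and
homomorphisms $\iota_j:\TT^m\to\TT^R$, given by integer matrices, such that
$$
\ell_i(\iota_j(\ma{h}))=Dh_i\quad(i\le m),\qquad
\ell_i(\iota_j(\ma{h}))=0\quad(i\in J_j).
$$

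Replace $\bal$ by $\bal+\iota_1(\ma{h}_1)+\dots+\iota_7(\ma{h}_7)$ and average
over $\ma{h}_1,\dots,\ma{h}_7\in\TT^m$. This leaves the integral unchanged. For
fixed $\bal$ the new integrand has the shape
$$
g(\ma{h}_1+\dots+\ma{h}_7)\prod_{j=1}^7B_j,\qquad\text{where}\quad
g(\ma{h})=\prod_{i\le m}f_i\big(\ell_i(\bal)+Dh_i\big),
$$
and where $|B_j|\le1$ and $B_j$ is independent of $\ma{h}_j$. Indeed, the
factors with $i\in J_j$ may be placed in $B_j$. The exponential is a constant
times a product of characters of the individual $\ma{h}_j$, and the $j$th of
these may be placed in any $B_{j'}$ with $j'\ne j$.

We now apply the Cauchy--Schwarz inequality seven times. The $j$th application
removes all copies of $B_j$ and duplicates the variable $\ma{h}_j$. It follows
that the average over $\ma{h}_1,\dots,\ma{h}_7$ has modulus at most
$\|g\|_{U^7}$. Since $g$ is a product of functions of separate coordinates,
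this norm factorises. The norm on $\TT$ is unaffected by translation and by
the measure-preserving homomorphism $h\mapsto Dh$. Thus
$\|g\|_{U^7}=\prod_{i\le m}\|f_i\|_{U^7}$ for every $\bal$.
\end{proof}

\section{Analysis of $\|\varphi\|_{U^7}$}\label{s:U7}

We return to a single sum $F$, as in \S\ref{s:sums}. The object of this
section is the following estimate.

\begin{lemma}\label{uniform}
There is an absolute constant $\eta\in(0,\frac14)$ for which the following
holds. Let $K_0=P^\eta$. Then there is a continuous function
$\chi:\TT\to[0,1]$, depending only on $P$ and $M$, such that
$$
K(\alpha)\ll K_0\ \text{ if }\chi(\alpha)\ne0,\qquad
K(\alpha)\gg K_0\ \text{ if }\chi(\alpha)\ne1,
$$
and such that $\varphi=P^{-d/2}\chi F$ satisfies
$\|\varphi\|_{U^7}\ll P^{-\eta/200}$.
\end{lemma}

Let $\Gamma$ be the principal congruence subgroup of level $2M$, and let
$Y=\Gamma\backslash\SL_2(\RR)$, with its invariant probability measure. Put
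$$
n(t)=\begin{pmatrix}1&2Mt\\0&1\end{pmatrix},\qquad
a_P=\begin{pmatrix}P^{-1}&0\\0&P\end{pmatrix},\qquad
g_\alpha=n(\alpha)a_P.
$$
As $\alpha$ runs over $\TT$, the point $\Gamma g_\alpha$ describes a closed
horocycle in $Y$, and
\begin{equation}\label{eq:shift}
g_{\alpha+t/P^2}=g_\alpha n(t).
\end{equation}
For a smooth function $\Phi$ on $Y$ let
$\|\Phi\|_{C^1}=\|\Phi\|_\infty+\sum_{\mathcal{D}}\|\mathcal{D}\Phi\|_\infty$,
where $\mathcal{D}$ runs over a basis of the left-invariant vector fields. This
norm is submultiplicative. Right translation by $g$ increases it by a factor
$O(\|g\|^2)$, where $\|g\|$ is the operator norm. Hence the function
$\Delta_t\Phi(y)=\Phi(yn(t))\overline{\Phi(y)}$ satisfies
\begin{equation}\label{eq:C1}
\|\Delta_t\Phi\|_{C^1}\ll(1+|t|)^2\|\Phi\|_{C^1}^2.
\end{equation}

We need two standard facts. It is important that their exponents do not depend
on $M$.

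\begin{lemma}\label{mixing}
Let $\Phi,\Psi$ be smooth functions on $Y$ with finite $C^1$-norm. Then we have
the following estimates.
\begin{enumerate}
\item For any $g\in\SL_2(\RR)$,
$$
\int_Y\Phi(yg)\overline{\Psi(y)}\d y=\int_Y\Phi\int_Y\overline\Psi
+O\big(\|g\|^{-1/3}\|\Phi\|_{C^1}\|\Psi\|_{C^1}\big).
$$
\item We have
$$
\int_\TT\Phi(g_\alpha)\d\alpha=\int_Y\Phi+O\big(P^{-1/12}\|\Phi\|_{C^1}\big).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Selberg \cite{selberg} showed that the non-zero Laplace eigenvalues for
$\Gamma$ are at least $\frac3{16}$. Thus the representation of $\SL_2(\RR)$ on
the functions of mean zero in $L^2(Y)$ is strongly $L^{4+\ve}$. By Cowling,
Haagerup and Howe \cite{chh}, its matrix coefficients at unit eigenvectors of
$\mathrm{SO}_2(\RR)$ are at most $\Xi(g)^{1/2}$, where
$\Xi(g)\ll\|g\|^{-1+\ve}$ is the Harish-Chandra function. Now decompose $\Phi$
and $\Psi$ into such eigenvectors. The $L^2$-norms of the components of $\Phi$
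have sum $O(\|\Phi\|_{C^1})$, by Parseval's identity and Cauchy's inequality,
and likewise for $\Psi$. This proves (1).

Part (2) follows by Margulis' thickening argument, as in \cite{km}. Let $b$ run
over the lower triangular matrices within a small distance $\xi$ of the
identity. The points $\Gamma n(\alpha)b$ form a tubular neighbourhood of a fixed
closed horocycle, and in the coordinates $(\alpha,b)$ the measure on $Y$ is a
product. Choose $\Psi\ge0$ supported in this neighbourhood and depending only
on $b$, with $\int_Y\Psi=1$ and $\|\Psi\|_{C^1}\ll\xi^{-3}$. We have
$n(\alpha)ba_P=g_\alpha\,a_P^{-1}ba_P$, and $a_P^{-1}ba_P$ is within $O(\xi)$ of
the identity. Therefore
$$
\int_Y\Phi(ya_P)\Psi(y)\d y=\int_\TT\Phi(g_\alpha)\d\alpha+O(\xi\|\Phi\|_{C^1}).
$$
We apply (1) and take $\xi=P^{-1/12}$.
\end{proof}

We next construct the cutoff. Define a smooth function on $Y$ by
$$
\mathcal{K}(g)=\Big(\sum_{\ma{0}\ne\ma{v}\in\ZZ^2}|\ma{v}g|^{-4}\Big)^{1/4}.
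$$
It is comparable to the reciprocal of the length of a shortest non-zero vector
in $\ZZ^2g$, and termwise differentiation gives
$\mathcal{D}\mathcal{K}\ll\mathcal{K}$. The vectors of $\ZZ^2g_\alpha$ are
$(u/P,P(2Mu\alpha+v))$. By \eqref{eq:best} those that are non-zero have length
$\gg H(\alpha)/P$, and this order is attained at $(u,v)=(q,-2Ma)$. Thus
\begin{equation}\label{eq:KK}
\mathcal{K}(g_\alpha)\asymp K(\alpha).
\end{equation}
Fix a smooth function $\psi_0:\RR\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to
$0$ on $[2,\infty)$. We put
$$
\chi_Y=\psi_0(\mathcal{K}/K_0),\qquad \chi(\alpha)=\chi_Y(g_\alpha).
$$
Then $\|\chi_Y\|_{C^1}\ll1$, and $\chi$ has the support properties required in
Lemma~\ref{uniform}.

We shall difference at widely separated scales, as one does in proofs of
multiple mixing \cite{beg}. Let
$$
T_0=K_0,\qquad T_j=T_{j-1}^{3000}\quad(1\le j\le6),
$$
and define $\eta$ by the requirement that $T_6=P^{1/400}$. Let $\nu_T$ denote
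the distribution of $t-t'$, where $t,t'$ are independent and uniform on
$[0,T]$. It is supported on $[-T,T]$ and has density at most $1/T$, so that
\begin{equation}\label{eq:nu}
\int(1+|t|)^{-1/3}\d\nu_T(t)\ll T^{-1/3}.
\end{equation}

The function $\varphi$ itself lives on a metaplectic cover of $Y$. One
differencing brings it down to $Y$.

\begin{lemma}\label{lift}
For $|t|\le T_1$ there is a smooth function $\Phi_t$ on $Y$ such that
$$
\partial_{t/P^2}\varphi(\alpha)=\Phi_t(g_\alpha),\qquad
\|\Phi_t\|_{C^1}\ll T_1^{13}.
$$
\end{lemma}

\begin{proof}
Write $F(\alpha+t/P^2)\overline{F(\alpha)}$ as a double sum over $\x$ and
$\ma{y}$, and substitute $\ma{u}=\x-\ma{y}$ and $\ma{z}=\x+\ma{y}$. The sum
becomes
$$
\sum_{\ma{u},\ma{z}\in\ZZ^d}\lambda^*(\ma{u},\ma{z})
w_t^*\Big(\frac{\ma{u}}P,\frac{\ma{z}}P\Big)e(\alpha\,\ma{u}\cdot\ma{z}),
$$
where
$$
w_t^*(\ma{u},\ma{z})=w\Big(\frac{\ma{z}+\ma{u}}2\Big)
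w\Big(\frac{\ma{z}-\ma{u}}2\Big)e\Big(\frac{t|\ma{z}+\ma{u}|^2}4\Big).
$$
Here $\lambda^*(\ma{u},\ma{z})=\lambda(\x)\lambda(\ma{y})$ if
$\ma{u}\equiv\ma{z}\pmod2$, and $\lambda^*(\ma{u},\ma{z})=0$ otherwise. This is
periodic modulo $2M$ in both variables, and so we may write
$$
\lambda^*(\ma{u},\ma{z})=\sum_{\ma{v}\bmod2M}c(\ma{u},\ma{v})
e\Big(\frac{\ma{v}\cdot\ma{z}}{2M}\Big),
$$
with $c$ also periodic modulo $2M$. Poisson summation in $\ma{z}$ now shows
that the sum equals $P^d\Theta_t(g_\alpha)$, where
$$
\Theta_t(g)=\sum_{\ma{u},\ma{v}\in\ZZ^d}c(\ma{u},\ma{v})
V_t\big((\ma{u},\ma{v})g\big),\qquad
V_t(\ma{u},\ma{v})=\int_{\RR^d}w_t^*(\ma{u},\ma{z})
e\Big(\frac{\ma{v}\cdot\ma{z}}{2M}\Big)\d\ma{z},
$$
and $(\ma{u},\ma{v})$ is regarded as a $d\times2$ matrix. The periodicity of
$c$ makes $\Theta_t$ invariant under $\Gamma$ on the left. By \eqref{eq:shift}
we may therefore take
$$
\Phi_t(y)=\chi_Y(yn(t))\,\chi_Y(y)\,\Theta_t(y).
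$$

The function $V_t$ has bounded support in $\ma{u}$. Six integrations by parts
show that $V_t$ and its first derivatives are
$O(T_1^7(1+|\ma{u}|+|\ma{v}|)^{-6})$. On the support of $\chi_Y$, any unit ball
in $\RR^{2d}$ contains $O(K_0^4)$ of the points $(\ma{u},\ma{v})g$. Applying
$\mathcal{D}$ to a term of $\Theta_t$ costs one power of the length of such a
point. Since $2d\le4$, we conclude that
$\|\chi_Y\Theta_t\|_{C^1}\ll T_1^7K_0^4$. The remaining factor of $\Phi_t$ has
$C^1$-norm $O(T_1^2)$.
\end{proof}

The Gowers norm will be reduced to the correlation
$$
\kappa(t)=\int_\TT\partial_{t/P^2}\varphi(\alpha)\d\alpha.
$$
An integer of size $O(P^2)$ has $O(P^\ve)$ representations as $|\x|^2$.
Parseval's identity therefore gives
\begin{equation}\label{eq:L2}
|\kappa(t)|\le\|\varphi\|_2^2\le P^{-d}\|F\|_2^2\ll P^\ve.
\end{equation}

\begin{lemma}\label{corr}
We have $\int|\kappa(t)|^2\d\nu_{T_1}(t)\ll P^\ve K_0^{-1}$.
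\end{lemma}

\begin{proof}
Let $T=T_1$. For $\xi\in\RR$ define an operator on functions on $\TT$ by
$$
\mathcal{A}_\xi f(\alpha)=\frac1T\int_0^Tf\Big(\alpha+\frac t{P^2}\Big)
e(-\xi t)\d t.
$$
It does not increase the $L^1$-norm or the $L^2$-norm. It multiplies the $n$th
Fourier coefficient by $\omega(n/P^2-\xi)$, where
$\omega(x)=T^{-1}\int_0^Te(xt)\d t\ll(1+T|x|)^{-1}$. Since
$\kappa(t)=\sum_n|\widehat\varphi(n)|^2e(nt/P^2)$, we have
$$
\int|\kappa|^2\d\nu_T=\sum_{n,n'}|\widehat\varphi(n)|^2|\widehat\varphi(n')|^2
\Big|\omega\Big(\frac{n-n'}{P^2}\Big)\Big|^2
\le\|\varphi\|_2^2\,\sup_\xi\|\mathcal{A}_\xi\varphi\|_2^2.
$$
By \eqref{eq:L2} it is enough to show that
$\|\mathcal{A}_\xi\varphi\|_2^2\ll P^\ve K_0^{-1}$, uniformly in $\xi$.

We start with the $L^1$-norm. There are $O(P^dT^{-1/2})$ vectors $\x\ll P$ for
which $|\x|^2$ lies in a given interval of length $P^2/T$. Hence
$$
P^{-d}\|\mathcal{A}_\xi F\|_2^2\ll P^{-d+\ve}\sum_{\x\ll P}
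\Big|\omega\Big(\frac{|\x|^2}{P^2}-\xi\Big)\Big|^2\ll P^\ve T^{-1/2}.
$$
Lemma~\ref{weyl} and \eqref{eq:tail} give
$P^{-d/2}\|(1-\chi)F\|_1\ll K_0^{-1}$. Taken together, these bounds imply that
\begin{equation}\label{eq:L1}
\|\mathcal{A}_\xi\varphi\|_1\ll K_0^{-1}.
\end{equation}

To pass to the $L^2$-norm, let $\rho_Y=\chi_Y\mathcal{K}$ and
$\rho(\alpha)=\rho_Y(g_\alpha)$. Then $\|\rho_Y\|_{C^1}\ll K_0$, and
$\varphi\ll\rho$ by Lemma~\ref{weyl} and \eqref{eq:KK}. The mean
$\rho_0=\int_Y\rho_Y$ is $O(1)$, by \eqref{eq:tail} and part (2) of
Lemma~\ref{mixing}. Both parts of that lemma, with \eqref{eq:C1} and
\eqref{eq:nu}, yield
\begin{align*}
\|\mathcal{A}_0\rho-\rho_0\|_2^2
&=\iint\Delta_t(\rho_Y-\rho_0)(g_\alpha)\d\alpha\d\nu_T(t)\\
&\ll K_0^2\big(T^{-1/3}+T^2P^{-1/12}\big)\ll K_0^{-2}.
\end{align*}
Since $\mathcal{A}_\xi\varphi\ll\mathcal{A}_0\rho$ pointwise, we deduce from
\eqref{eq:L2} and \eqref{eq:L1} that
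$$
\|\mathcal{A}_\xi\varphi\|_2^2\ll\rho_0\|\mathcal{A}_\xi\varphi\|_1
+\|\varphi\|_2\,\|\mathcal{A}_0\rho-\rho_0\|_2\ll P^\ve K_0^{-1},
$$
as required.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{uniform}]
For any bounded measurable $f$ on $\TT$ and any $T>0$, Cauchy's inequality
gives
\begin{align*}
\iint\partial_hf(\alpha)\d\alpha\d h=\Big|\int_\TT f\Big|^2
&\le\int_\TT\Big|\frac1T\int_0^Tf\Big(\alpha+\frac t{P^2}\Big)\d t\Big|^2\d\alpha\\
&=\iint\partial_{t/P^2}f(\alpha)\d\alpha\d\nu_T(t).
\end{align*}
We apply this to the variables $h_1,\dots,h_6$ in turn in the definition of
$\|\varphi\|_{U^7}$. For $|t_j|\le T_j$ put $\Psi_1=\Phi_{t_1}$, and put
$\Psi_j=\Delta_{t_j}\Psi_{j-1}$ for $2\le j\le6$. By Lemma~\ref{lift} and
\eqref{eq:shift} the result is
\begin{equation}\label{eq:local}
\|\varphi\|_{U^7}^{128}\le\int\Big|\int_\TT\Psi_6(g_\alpha)\d\alpha\Big|^2
\d\nu_{T_1}(t_1)\cdots\d\nu_{T_6}(t_6).
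\end{equation}
Induction with \eqref{eq:C1} shows that $\|\Psi_j\|_{C^1}\ll T_j^{13}$ for each
$j$. By part (2) of Lemma~\ref{mixing} we may replace the inner integral in
\eqref{eq:local} by $\int_Y\Psi_6$, at a total cost of
$O(P^{-1/12}T_6^{26})=O(K_0^{-1})$.

For $2\le j\le6$, part (1) of Lemma~\ref{mixing} gives
$$
\int_Y\Psi_j=\Big|\int_Y\Psi_{j-1}\Big|^2+O\big((1+|t_j|)^{-1/3}T_{j-1}^{26}\big).
$$
Let $1\le n\le32$. Raising to the $n$th power and using \eqref{eq:nu}, we obtain
$$
\int\Big|\int_Y\Psi_j\Big|^n\d\nu_{T_j}(t_j)
=\Big|\int_Y\Psi_{j-1}\Big|^{2n}+O\big(T_j^{-1/3}T_{j-1}^{832}\big).
$$
The error here is $O(K_0^{-1})$. We use this with $n=2^{7-j}$ for
$j=6,5,\dots,2$, and arrive at
$$
\|\varphi\|_{U^7}^{128}\le\int\Big|\int_Y\Phi_t\Big|^{64}\d\nu_{T_1}(t)
+O(K_0^{-1}).
$$
A further use of part (2) of Lemma~\ref{mixing} replaces $\int_Y\Phi_t$ by
$\kappa(t)$, with an error $O(P^{-1/12}T_1^{832})=O(K_0^{-1})$. Now
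\eqref{eq:L2} and Lemma~\ref{corr} show that
$\|\varphi\|_{U^7}^{128}\ll P^{\ve-\eta}$, which is more than we need.
\end{proof}

\section{Concluding steps}\label{s:end}

We can now prove Theorem~\ref{mainS}. With $\eta$ as in Lemma~\ref{uniform},
put
$$
\sigma=\frac{\eta}{200},\qquad\theta=\frac{\sigma}{1000}.
$$
If $s>4R$ the theorem follows from Lemmas~\ref{majorarcs} and \ref{large}, so
we assume that $s\le4R$.

Lemma~\ref{vonneumann} applies to products of functions of the individual
$\ell_i(\bal)$, and we therefore cover $\mathfrak{n}$ by such products. For
$j\ge0$ let $1_j$ be the indicator function of the set where
$2^j\le K(\alpha)<2^{j+1}$. For each $i$ we write the constant function $1$ on
$\TT$ as a sum of $O(\log P)$ non-negative \emph{pieces}, and we give each
piece a \emph{size}.
\begin{enumerate}
\item For $i>m$ the pieces are the $1_j$, of size $2^j$.
\item For $i\le m$ the pieces are the $(1-\chi)1_j$, of size $2^j$, together
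with $\chi$, of size $1$.
\end{enumerate}
Pieces that vanish identically are discarded. Call a choice of pieces
$(\pi_1,\dots,\pi_k)$ \emph{small} if the product of their sizes is at most
$P^{50\theta R}$, and put
$$
\Omega(\bal)=\sum_{(\pi_1,\dots,\pi_k)\ \mathrm{small}}\
\prod_{i=1}^k\pi_i\big(\ell_i(\bal)\big).
$$
Then $0\le\Omega\le1$. A piece that does not vanish at $\alpha$ has size at
most $K(\alpha)$, and so $\Omega=1$ on $\mathfrak{n}$. On $\mathfrak{M}$, by
\eqref{eq:major}, every piece that does not vanish has size $\gg P^{1/2}$, and
so $\Omega=0$ there. It follows from \eqref{eq:circle} that
\begin{equation}\label{eq:split}
S(P)=\int_{\mathfrak{M}}\mathcal{F}+\int_{\TT^R}\Omega\mathcal{F}
+O\Big(\int_{\mathfrak{m}\setminus\mathfrak{n}}|\mathcal{F}|\Big).
\end{equation}
The first and last terms are dealt with by Lemmas~\ref{majorarcs} and
\ref{large}.

Consider a small choice of pieces. For $i\le m$, any piece other than $\chi$
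has size $\gg P^\eta$. For large $P$ the number of $i\le m$ with
$\pi_i\ne\chi$ is therefore at most $51\theta R/\eta\le m/2$. This leaves at
least $m/2\ge R/6$ indices $i\le m$ with $\pi_i=\chi$. For these,
Lemma~\ref{uniform} gives
$$
\|\pi_iF_i\|_{U^7}\ll P^{d/2-\sigma}.
$$
For every other index, Lemma~\ref{weyl} shows that $\|\pi_iF_i\|_\infty$ is
$O(P^{d/2})$ times the size of $\pi_i$. By Lemma~\ref{vonneumann}, with
$f_i=\pi_iF_i$, this choice of pieces contributes
$$
\ll P^{s/2+50\theta R-\sigma R/6}
$$
to the middle term of \eqref{eq:split}. Now $s/2\le s-2R+\theta R/2$ and
$\sigma/6>166\theta$. Summing over the $O((\log P)^k)$ choices, we conclude
that
$$
\int_{\TT^R}\Omega\mathcal{F}\ll P^{s-2R-100\theta R}.
$$
Theorem~\ref{mainS} follows.

To deduce \eqref{eq:r}, let $R=k-n$. Let $\ma{a}_1,\dots,\ma{a}_k$ be the
columns of an integer matrix whose rows form a basis for the linear relations
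among $L_1,\dots,L_k$. If $R$ of these columns were dependent, there would be a
relation among the other $n$ forms, which is impossible. The vectors
$(L_1(\ma{u}),\dots,L_k(\ma{u}))$ form a subgroup, of finite index $M$ say, in
$\{\ma{y}\in\ZZ^k:\sum_i\ma{a}_iy_i=\ma{0}\}$. Membership of this subgroup
depends only on $\ma{y}$ modulo $M$. Hence the sum in \eqref{eq:r} is a finite
sum of quantities $S(P)$ with $d=2$, $\ma{b}=\ma{0}$ and $w_i(\x)=W_i(|\x|^2)$.
The hypothesis on $k$ ensures that $R\ge2$ and $2k\ge(4-\theta)R$, and we have
$s-2R=2n$.

Finally we turn to Theorem~\ref{main}, for which we take $d=1$ and
$\ma{b}=\ma{0}$. For each place $v$ let $\omega_v$ be the Leray measure on the
non-zero solutions of \eqref{eq:X} over $\QQ_v$. It is homogeneous of degree
$s-2R\ge4$, and so it is finite on bounded sets. Fix $\ma{r}\in\ZZ^s$ with
$\gcd(\ma{r},M)=1$, and let $\lambda_i$ be the indicator function of $r_i$
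modulo $M$. Since \eqref{eq:SJ} converges absolutely, Fourier inversion and
orthogonality give the usual interpretations
$$
\mathfrak{J}(\ma{0})=\int\prod_{i=1}^sw_i(x_i)\d\omega_\infty,\qquad
\mathfrak{S}(\ma{0})=\prod_p\omega_p(\ma{r}+M\ZZ_p^s),
$$
the product being absolutely convergent.

Let $\mathcal{B}\subset\RR^s$ be a bounded set whose boundary is
$\omega_\infty$-null. Its indicator function lies between two finite linear
combinations of weights $\prod_iw_i(x_i)$ whose integrals against
$\omega_\infty$ are arbitrarily close. Thus Theorem~\ref{mainS} shows that the
number of solutions $\x\in P\mathcal{B}$ of \eqref{eq:X} with
$\x\equiv\ma{r}\pmod M$ is
$$
\big(\omega_\infty(\mathcal{B})\,\mathfrak{S}(\ma{0})+o(1)\big)P^{s-2R}.
$$
We impose primitivity by M\"obius inversion. The value of
$\mathfrak{S}(\ma{0})$ is unchanged when $\ma{r}$ is multiplied by a unit
modulo $M$. Moreover, for every $P>0$ there are $O(P^{s-2R})$ non-zero
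solutions in $P\mathcal{B}$, so that dominated convergence applies. The number
of primitive solutions is therefore
\begin{equation}\label{eq:equi}
\Big(\omega_\infty(\mathcal{B})\prod_p
\omega_p\{\x\in\ma{r}+M\ZZ_p^s:p\nmid\x\}+o(1)\Big)P^{s-2R}.
\end{equation}

Take $M=1$ and $P^{s-2R}=B$, and let $\mathcal{B}$ be the unit ball of
$\|\cdot\|$, whose boundary is null by homogeneity. Each rational point
corresponds to two primitive vectors. Hence $N(B)=(c_X+o(1))B$, with
$$
c_X=\tfrac12\,\omega_\infty(\mathcal{B})\prod_p
\omega_p\{\x\in\ZZ_p^s:p\nmid\x\}.
$$
For a smooth complete intersection of dimension at least $3$, this product of
local densities is Peyre's constant \cite[\S5]{peyre}. Since $X$ is smooth,
every non-empty open set of non-zero local solutions has positive measure.
Consequently \eqref{eq:equi} produces rational points in any non-empty open
subset of $\prod_vX(\QQ_v)$. This gives the Hasse principle and weak
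approximation, and Theorem~\ref{main} is proved.

\end{document}
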